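\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inter}{\operatorname{int}}

\title[Signed targets and the ABP method on the sphere]
{Signed ABP Targets and the Isoperimetric Inequality for Minimal
Submanifolds of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

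\begin{document}

\begin{abstract}
We prove the sharp isoperimetric inequality for compact immersed minimal
hypersurfaces of $\Sph^4$ and $\Sph^5$: for every volume below that of the
equator, totally geodesic caps are the unique minimizers of boundary area.  In
every dimension the same holds for hypersurfaces up to the volume of a cap of
radius $\arctan2$, and in codimensions two and three up to the volume of a cap
of radius $\pi/6$.  No topological or stability assumption is made, and
nonminimal submanifolds are allowed if $\int|H|$ is added to the boundary area.
The proof applies the ABP method to a logarithmic cost and to a target measure
that changes sign.  The negative part of the target is controlled by the
convexity of the fibers of the global contact set.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation and background}

Among domains of given volume in the round sphere $\Sph^n$, caps have the least
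boundary area \cite{Schmidt}.  It is an old question whether caps keep this
property when they compete with all compact $n$-dimensional minimal
submanifolds of a larger sphere $\Sph^{n+m}$; see \cite{ChoeGulliver,Choe} for
this circle of problems.  For two-dimensional minimal disks the answer follows
from Bol's inequality \cite{BarbosaDoCarmo}.  Choe and Gulliver
\cite{ChoeGulliver} proved $2\pi A\leq L^2+A^2$ for minimal surfaces of area $A$
and boundary length $L$ in a hemisphere, where the sharp constant would be
$4\pi$.  They also obtained optimal inequalities for a modified volume on
certain minimal submanifolds.  The general inequalities of Allard,
Michael--Simon and Hoffman--Spruck \cite{Allard,MichaelSimon,HoffmanSpruck} are
not sharp.

In Euclidean space the corresponding problem was solved by Almgren for area
minimizers \cite{Almgren}, by Brendle in codimension at most two
\cite{Brendle}, and by Han and Xu in codimension at most four \cite{HanXu}.  The
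last two proofs use the Alexandrov--Bakelman--Pucci (ABP) method, which Cabr\'e
had applied to domains \cite{Cabre}; a transport version is given in
\cite{BrendleEichmair}.  For a minimal submanifold $\Sigma^n$ of
$\Sph^{n+m}\subset\R^{n+m+1}$ with $m\leq3$, these theorems give
\[
 |\partial\Sigma|+n|\Sigma|\geq n\omega_n^{1/n}|\Sigma|^{\frac{n-1}n},
\]
where $\omega_n$ is the volume of the unit $n$-ball.  This bound is sharp only
as $|\Sigma|\to0$, and it is empty once $|\Sigma|\geq\omega_n$.  Case and
Mengesha \cite{CaseMengesha} recently proved the sharp $L^2$-Sobolev inequality
for submanifolds of spheres.  Their conformal argument does not address the
$L^1$ problem.

We settle the question for hypersurfaces of $\Sph^4$ and $\Sph^5$, at all
volumes.  In arbitrary dimension we settle it in codimension at most three, for
the volumes of all caps up to an explicit radius that does not depend on $n$.
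As far as we know, for $n\geq3$ the sharp inequality for general minimal
submanifolds of the sphere was not known at any positive volume.

Our starting point is the key observation of Han and Xu \cite{HanXu}.  If the
contact set is defined by global minimization, then its area formula is an
identity, its fibers are convex, and the $n$th root of the Jacobian is concave
on each fiber.  They use these facts to gain two codimensions.  We use them to
overcome a different difficulty.  In our construction the radial target measure
is dictated by the requirement that caps give equality, and it is not positive:
it has a positive layer on the boundary of a ball and a negative density
inside.  An upper bound for the Jacobian cannot be integrated against such a
measure.  However, a convex fiber that collects much of the positive layer must
also contain much of the negative interior, and this restores the inequality.

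Some other ingredients also have precedents.  The logarithmic cost is that of
the far-field refractor problem \cite{GutierrezHuang}.  The logarithmic gradient
of a Robin eigenfunction is central to the Bossel--Daners inequality
\cite{Daners}.  As in the linear programming method of Kloeckner and Kuperberg
\cite{KloecknerKuperberg}, we prove an inequality that is linear in volume and
boundary area and is exact on one model ball.

\subsection{Main results}

Throughout, $n\geq2$, $m\geq1$, and $X:\Sigma^n\to\Sph^{n+m}\subset\R^{n+m+1}$
is a smooth immersion of a compact manifold with smooth, possibly empty,
boundary.  The normal space $N_x\Sigma$, the second fundamental form $\II$ and
the mean curvature vector $H=\tr\II$ are taken in the sphere.  We write $g$ and
$\mathrm d\mu$ for the induced metric and measure, and $\eta$ for the outward
unit conormal.  The operators $\nabla$, $D^2$ and $\Delta$ are those of $g$.
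For $0<r<\pi$, let $S_r$ be a closed geodesic ball of radius $r$ in a totally
geodesic $\Sph^n\subset\Sph^{n+m}$, and put
\[
 V(r)=|S_r|=|\Sph^{n-1}|\int_0^r\sin^{n-1}\phi\dd\phi,
 \qquad P(r)=|\partial S_r|=|\Sph^{n-1}|\sin^{n-1}r .
\]

Fix $\beta>0$ and set $\kappa=\beta/\sqrt{1+\beta^2}$.  Let $u\in C^2(\Sigma)$
satisfy
\begin{equation}\label{boundary condition}
 \partial_\eta u=\beta\qquad\text{on }\partial\Sigma.
\end{equation}
For $|\xi|\leq\kappa$, consider the positive function
$L_\xi=1-\langle\xi,X\rangle$ on $\Sigma$.  Write $v=\nabla u$, and for
$(\ell,y)\in\R\times N_x\Sigma$ put
\begin{align*}
 \Phi(x,\ell,y)&=(1-\ell)X(x)+\ell v(x)+y,\\
 Q_x(\ell,y)&=(1-\ell)g+\ell\,(D^2u-v\otimes v)-\langle\II,y\rangle .
\end{align*}
The global contact set is
\begin{equation}\label{contact set}
\begin{split}
 \cC=\big\{(x,\ell,y):\;&x\in\inter\Sigma,\quad
 \xi=\Phi(x,\ell,y)\text{ satisfies }|\xi|\leq\kappa,\\
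 &e^{u(z)}L_\xi(z)\geq e^{u(x)}L_\xi(x)\text{ for all }z\in\Sigma\big\}.
\end{split}
\end{equation}
Its fiber over $x$ is denoted by $\cC_x\subset\R\times N_x\Sigma$.  As in
\cite{HanXu}, self-intersections are accounted for by the multiplicity
\[
 \vartheta(x)=\#\{z\in\Sigma:X(z)=X(x),\ u(z)=u(x)\}.
\]

\begin{theorem}[Area formula for the logarithmic contact set]
\label{area theorem}
Let $u\in C^2(\Sigma)$ satisfy \eqref{boundary condition}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every fiber $\cC_x$ is compact and convex.  On $\cC$ one has
\[
 Q_x(\ell,y)\geq0,\qquad \ell\geq1-\kappa,\qquad |y|\leq\beta\ell .
\]
\item For every bounded Borel function $\varphi$, of either sign,
\begin{equation}\label{area formula}
 \int_{\cC}\varphi(\Phi)\,\frac{\det Q_x(\ell,y)}{\vartheta(x)}
 \dd\ell\dd y\dd\mu(x)=\int_{\{|\xi|<\kappa\}}\varphi(\xi)\dd\xi .
\end{equation}
\end{enumerate}
\end{theorem}

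\begin{remark}[Relation to optimal transport]
If $\varphi$ is a probability density, the integrand on the left of
\eqref{area formula} defines a plan with second marginal $\varphi\dd\xi$.  By
Kantorovich duality this plan is optimal for the cost $\log L_\xi(x)$.  Thus
Theorem \ref{area theorem} is a spherical counterpart of
\cite[Theorem~1.1]{HanXu}.  We shall apply it to targets that are not positive.
\end{remark}

We compare $(\Sigma,u)$ with one of two models, indexed by $a\in\{0,1\}$.  The
model is the cap $S_\theta$ with the function $u_*$, where
\begin{equation}\label{model}
 \theta=(1+a)\arctan\beta,\qquad u_*=-\log(a+\cos\phi),
\end{equation}
and $\phi$ is the distance to the center of the cap.  Since
$|\nabla u_*|=\tan\frac{\phi}{1+a}$, the function $u_*$ satisfies
\eqref{boundary condition}.  Define
\[
 \tau(x)=\frac{1+\beta^2}{1+|v(x)|^2},\qquad
 q_x(\ell)=1-\frac a2\bigl(1+|v(x)|^2\bigr)\ell,
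\]
and let $\Omega=\{x\in\inter\Sigma:\tau(x)>1\}$.  The function $\tau$ of the
model is denoted by $\tau_*$.  We shall see that $q_x>0$ on $\cC_x$ and that
$Q_x=q_xg$ in the model.  For $x\in\Omega$ set
\[
 b(x)=\max_{\cC_x}\frac{\det Q_x}{q_x^{\,n}},
\]
with $b(x)=0$ if $\cC_x$ is empty.

\begin{theorem}[Sharp averaged estimate for the contact fibers]
\label{fiber theorem}
Let $u\in C^2(\Sigma)$ satisfy \eqref{boundary condition}, and assume one of the
following:
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $m=1$, $n\leq4$, $a=1$, and $j(\tau)=n-1-(n-2)/\tau$;
\item $m=1$, $a=0$, $\beta\leq2$, and $j(\tau)=1$ or $j(\tau)=1/\tau$;
\item $m=3$, $a=0$, $\beta\leq1/\sqrt3$, and $j(\tau)=1$ or $j(\tau)=1/\tau$.
\end{enumerate}
Then
\begin{equation}\label{fiber estimate}
 \int_\Omega\frac{b}{\vartheta}\,j(\tau)\dd\mu
 \geq\int_{S_\theta}j(\tau_*)\dd\mu .
\end{equation}
The model gives equality.  If equality holds, then for almost every
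$x\in\Omega$ with $b(x)>0$ one has $\det Q_x=b(x)q_x^n$ on a nonempty open
subset of $\R\times N_x\Sigma$ contained in $\cC_x$.
\end{theorem}

No equation for $u$ is assumed in Theorem \ref{fiber theorem}.  A suitable
choice of $u$ and $\beta$ gives our main application.

\begin{corollary}[Sharp isoperimetric inequality in the sphere]
\label{main corollary}
Let $X:\Sigma^n\to\Sph^{n+m}$ be a smooth immersion of a compact manifold with
smooth, possibly empty, boundary, and suppose that $|\Sigma|=V(r)$ for some
$r\in(0,\pi)$.  Assume one of the following:
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $m=1$ and $2\leq n\leq4$, with no restriction on $r$;
\item $m=1$, $n\geq2$, and $r\leq\arctan2$;
\item $m\leq3$, $n\geq2$, and $r\leq\pi/6$.
\end{enumerate}
Then
\begin{equation}\label{main inequality}
 |\partial\Sigma|+\int_\Sigma|H|\dd\mu\geq P(r).
\end{equation}
Equality holds if and only if $X$ is an embedding onto a totally geodesic cap of
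radius $r$.
\end{corollary}

For example, a compact minimal hypersurface of $\Sph^4$ with volume
$\pi(2r-\sin2r)$ has boundary area at least $4\pi\sin^2r$.  It need not be
embedded, orientable, stable, or contained in a hemisphere.  Sharp
P\'olya--Szeg\H{o} and Faber--Krahn inequalities follow in
Subsection~\ref{section symmetrization}.

We do not prove \eqref{main inequality} in full generality.  Hypersurfaces with
$n\geq5$ and $r>\arctan2$ are not covered.  Neither are codimensions two and
three with $r>\pi/6$, nor codimensions $m\geq4$.  The obstruction in the
hypersurface case is described after Lemma \ref{weights lemma}.

\subsection{Organization}

Section~\ref{section contact} proves the area formula and computes the contact
set of the model.  Section~\ref{section fiber} studies signed measures that give
nonnegative mass to the complement of every convex set.  We construct such
measures on disks and on four-dimensional balls, and deduce Theorem
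\ref{fiber theorem}.  In Section~\ref{section applications} we solve a boundary
value problem in which both $u$ and $\beta$ are unknown.  The fiber estimate
then bounds the left side of \eqref{main inequality} from below by a tangent
line of the isoperimetric profile.  The equality case and symmetrization are
treated last.

\section{The logarithmic contact set}\label{section contact}

The argument follows that of \cite[Section~2]{HanXu}, with $e^uL_\xi$ in place
of $u-\langle X,\xi\rangle$.  Since $(X,u)$ is locally injective and $\Sigma$ is
compact, $\vartheta$ is bounded and upper semicontinuous.  The set $\cC$ is
closed in the bundle $\R\oplus N\Sigma$ over $\inter\Sigma$.  In particular,
both are Borel.

\begin{proof}[Proof of Theorem \ref{area theorem}]
For fixed $x$, the map $(\ell,y)\mapsto\Phi(x,\ell,y)$ is affine and injective,
and the inequalities in the second line of \eqref{contact set} are affine in
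$\xi$.  Hence $\cC_x$ is compact and convex.

If $|\xi|\leq\kappa$ and $e$ is a unit vector orthogonal to $X(x)$, then
\[
 |\langle\xi,e\rangle|+\beta\langle\xi,X(x)\rangle
 \leq\sqrt{1+\beta^2}\,|\xi|\leq\beta .
\]
Therefore
\begin{equation}\label{Lipschitz}
 |\langle\xi,e\rangle|\leq\beta L_\xi(x),
\end{equation}
with strict inequality if $|\xi|<\kappa$.  For $\xi=\Phi(x,\ell,y)$ we have
$L_\xi(x)=\ell$.  This gives $\ell\geq1-\kappa$ and $|y|\leq\beta\ell$ on $\cC$.

A point $x$ is critical for $u+\log L_\xi$ exactly when the component of $\xi$
tangent to $\Sigma$ equals $L_\xi(x)v(x)$.  Equivalently, $\xi=\Phi(x,\ell,y)$
for some $(\ell,y)$, which is then unique.  Since $D^2X=\II-gX$, at such a point
\[
 \ell\,D^2(u+\log L_\xi)
 =\ell D^2u+(1-\ell)g-\langle\II,y\rangle-\ell\,v\otimes v=Q_x(\ell,y).
\]
At an interior minimum this form is nonnegative, which proves (i).

Let $e_1,\dots,e_n$ be an orthonormal basis of $T_x\Sigma$.  In an orthonormal
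trivialization of the normal bundle, $\partial_\ell\Phi=v-X$, the
$y$-derivatives of $\Phi$ form an orthonormal basis of $N_x\Sigma$, and
\[
 \partial_i\Phi-\ell\langle v,e_i\rangle\,\partial_\ell\Phi
 \equiv Q_x(\ell,y)e_i\pmod{N_x\Sigma}.
\]
Thus the Jacobian of the $C^1$ map $\Phi$ equals $\det Q_x(\ell,y)$ on $\cC$.

Now let $|\xi|<\kappa$.  By \eqref{boundary condition} and \eqref{Lipschitz},
$\partial_\eta(u+\log L_\xi)>0$ on $\partial\Sigma$.  Hence all minimizers of
$e^uL_\xi$ are interior, and they correspond bijectively to the points of
$\cC\cap\Phi^{-1}(\xi)$.  The function $\Psi(\xi)=\min_\Sigma e^uL_\xi$ is
concave, and every minimizer $x$ provides the supergradient $-e^{u(x)}X(x)$.
Where $\Psi$ is differentiable, all minimizers therefore have the same value of
$e^uX$.  Since $|X|=1$, they form exactly one fiber of $(X,u)$.  Consequently,
\[
 \sum_{(x,\ell,y)\in\cC\cap\Phi^{-1}(\xi)}\frac1{\vartheta(x)}=1
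 \qquad\text{for almost every }|\xi|<\kappa .
\]
The area formula \cite[\S3.2]{Federer} gives \eqref{area formula}.
\end{proof}

We use coordinates $\zeta=(\zeta_0,\zeta')\in\R\times N_x\Sigma$ on each fiber,
defined by
\[
 \ell=\frac{\tau-\sqrt\tau\,\zeta_0}{1+\beta^2},\qquad
 y=\frac{\zeta'}{\sqrt{1+\beta^2}},\qquad \tau=\tau(x).
\]
From $|\Phi|^2=(1-\ell)^2+\ell^2|v|^2+|y|^2$ we obtain
\begin{equation}\label{coordinates}
 (1+\beta^2)(1-|\Phi|^2)=\tau-|\zeta|^2,
 \qquad
 \mathrm d\ell\dd y=(1+\beta^2)^{-\frac{m+2}2}\sqrt\tau\dd\zeta .
\end{equation}
Thus $|\Phi|\leq\kappa$ if and only if $\zeta$ belongs to the ball
\[
 D_\tau=\{\zeta\in\R^{m+1}:|\zeta|^2\leq\tau-1\}.
\]
In particular, $\cC_x$ has at most one point if $x\notin\Omega$.  In these
coordinates $q_x$ becomes
\begin{equation}\label{q formula}
 q=1\quad\text{if }a=0,\qquad
 q=\frac12\Bigl(1+\frac{\zeta_0}{\sqrt\tau}\Bigr)\quad\text{if }a=1.
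\end{equation}
Since $|\zeta_0|/\sqrt\tau\leq\kappa$ on $D_\tau$, we have $q\geq(1-\kappa)/2$
there.  It follows that $b$ is bounded and upper semicontinuous on $\Omega$.

\begin{lemma}\label{model lemma}
For the model \eqref{model} one has $\vartheta=1$, $Q_x=q_xg$, and
$\cC_x=D_{\tau_*(x)}$ at every interior point $x$.
\end{lemma}

\begin{proof}
Put $w=e^{-u_*}=a+\cos\phi$.  Then $\II=0$ and
\[
 D^2u_*-v\otimes v=-\frac{D^2w}{w}=\frac{\cos\phi}{a+\cos\phi}\,g
 =\Bigl(1-\frac a2(1+|v|^2)\Bigr)g .
\]
Hence $Q_x=q_xg$.  Let $\xi=\Phi(x,\ell,y)$ with $|\xi|\leq\kappa$.  The function
$L_\xi-\frac{\ell}{w(x)}w$ is the restriction to $\Sph^n$ of an affine function.
It vanishes at $x$ together with its gradient, and its Hessian there is
$Q_x(\ell,y)>0$.  A local minimum of an affine function on a sphere is global.
Thus $L_\xi/w\geq\ell/w(x)$ on $S_\theta$, that is, $(\ell,y)\in\cC_x$.
\end{proof}

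Write $f_x=\det Q_x\,\mathbf1_{\cC_x}$, regarded as a function on $D_{\tau(x)}$.
The right side of \eqref{area formula} does not depend on $(\Sigma,u)$.  By
\eqref{coordinates} and Lemma \ref{model lemma}, every bounded Borel function
$\chi$ on $[1,1+\beta^2]$ therefore satisfies
\begin{equation}\label{comparison identity}
\begin{split}
 &\int_\Omega\frac{\sqrt\tau}{\vartheta}
 \int_{D_\tau}\chi(\tau-|\zeta|^2)f_x(\zeta)\dd\zeta\dd\mu\\
 &\qquad=\int_{S_\theta}\sqrt{\tau_*}
 \int_{D_{\tau_*}}\chi(\tau_*-|\zeta|^2)\,q(\zeta)^n\dd\zeta\dd\mu .
\end{split}
\end{equation}

\section{The signed fiber estimate}\label{section fiber}

Call a finite signed measure $\nu$ on a closed ball $D$ \emph{admissible} if
\[
 \nu(D\setminus B)\geq0\qquad\text{for every compact convex set }B\subset D,
\]
the empty set included.  The next lemma shows that an admissible measure can be
used in the ABP argument as if it were positive.

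\begin{lemma}\label{layer lemma}
Let $x\in\Omega$ and $\tau=\tau(x)$.  For $s>0$, the set
$B_s=\{\zeta\in D_\tau:f_x\geq sq^n\}$ is compact and convex.  If $\rho$ is a
finite signed measure on $D_\tau$ and $\nu=q^n\rho$ is admissible, then
\begin{equation}\label{layer cake}
 \int_{D_\tau}\bigl(b(x)q^n-f_x\bigr)\dd\rho
 =\int_0^{b(x)}\nu(D_\tau\setminus B_s)\dd s\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Both $Q_x$ and $q$ are affine in $\zeta$, and $\det^{1/n}$ is concave on
positive semidefinite matrices.  Hence $(\det Q_x)^{1/n}-s^{1/n}q$ is continuous
and concave on the compact convex set $\cC_x$.  It is nonnegative exactly on
$B_s$.  To obtain \eqref{layer cake}, integrate the pointwise identity
$f_x/q^n=\int_0^{b(x)}\mathbf1_{B_s}\dd s$ against $\nu$.
\end{proof}

For hypersurfaces the fibers are planar, and admissibility can be tested on
half-planes.

\begin{lemma}\label{planar lemma}
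Let $D\subset\R^2$ be a closed disk.  Let $\nu$ be a finite signed measure on
$D$ without atoms whose restriction to $\inter D$ is nonpositive.  If
$\nu(D\cap U)\geq0$ for every open half-plane $U$, then $\nu$ is admissible.
\end{lemma}

\begin{proof}
Let $B\subset D$ be compact and convex, and put $E=B\cap\partial D$.  If $E$ has
at most one point, then $\nu(B)\leq0\leq\nu(D)$.  Otherwise let $K\subset B$ be
the convex hull of $E$.  Since $B\setminus K\subset\inter D$, we have
$\nu(D\setminus B)\geq\nu(D\setminus K)$.  Each component of
$\partial D\setminus E$ is an open arc with distinct endpoints.  The chord
joining them cuts off a set $D\cap U$ containing the arc, where $U$ is an open
half-plane.  These countably many sets are disjoint, and their union is
$D\setminus K$.  Thus $\nu(D\setminus K)\geq0$.
\end{proof}

Let $\sigma_s$ be the uniform probability measure on the circle
$\{|\zeta|^2=s\}\subset\R^2$.  For a smooth nonincreasing function $W$ on
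$[1,\infty)$ with $W(1)=1$, and for $\tau>1$, define
\begin{equation}\label{signed measure}
 \rho_\tau^W=\sigma_{\tau-1}+\int_1^\tau W'(t)\,\sigma_{\tau-t}\dd t .
\end{equation}
This measure has no atoms, is nonpositive on $\inter D_\tau$, and has total mass
$W(\tau)$.  Its values on half-planes are governed by the Abel transform
\[
 G(h)=\frac12\int_1^h\frac{W(t)}{\sqrt{h-t}}\dd t .
\]

\begin{lemma}\label{Abel lemma}
Let $(z_1,z_2)$ be any orthonormal linear coordinates on $\R^2$.  The
push-forward of $\rho_\tau^W$ under $z_1$ has density
$\frac2\pi G'(\tau-z_1^2)$ on $\{z_1^2<\tau-1\}$.  If $G$ is nondecreasing, then
$q^n\rho_\tau^W$ is admissible for every affine function $q$ that is positive on
$D_\tau$.
\end{lemma}

\begin{proof}
For integers $k\geq0$ and for $h>1$ put
\[
 G_k(h)=(h-1)^{k-\frac12}+\int_1^h(h-t)^{k-\frac12}W'(t)\dd t .
\]
The push-forward of $z_2^{2k}\sigma_s$ under $z_1$ has density
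$\frac1\pi(s-z_1^2)^{k-1/2}$ on $\{z_1^2<s\}$.  Hence the push-forward of
$z_2^{2k}\rho_\tau^W$ has density $\frac1\pi G_k(\tau-z_1^2)$.  Odd powers of
$z_2$ contribute zero by symmetry.  Integration by parts gives $G_1=G$.  For
$k\geq1$ we have $G_k(1+)=0$ and $G_k'=(k-\frac12)G_{k-1}$.  In particular
$G_0=2G'$, which proves the first assertion.

If $G'\geq0$, then $G_k\geq0$ for all $k$ by induction.  Write
$q=q_0(z_1)+cz_2$, where $q_0(z_1)=q(z_1,0)>0$.  The push-forward of
$q^n\rho_\tau^W$ under $z_1$ has density
\[
 \frac1\pi\sum_{0\leq2k\leq n}\binom n{2k}q_0(z_1)^{n-2k}c^{2k}\,
 G_k(\tau-z_1^2)\geq0 .
\]
The coordinates were arbitrary, so every half-plane has nonnegative mass.  Lemma
\ref{planar lemma} completes the proof.
\end{proof}

In case (A) we use the weights
\begin{equation}\label{weights}
\begin{aligned}
 W(t)&=\tfrac12\bigl(t^{-1/2}+t^{-3/2}\bigr)&&\text{if }n=2,3,\\
 W(t)&=\tfrac18\bigl(3t^{-1/2}+2t^{-3/2}+3t^{-5/2}\bigr)&&\text{if }n=4.
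\end{aligned}
\end{equation}
In cases (B) and (C) we use $W(t)=t^{-\gamma}$, with $\gamma=\frac12$ if $j=1$
and $\gamma=\frac32$ if $j=1/\tau$.

\begin{lemma}\label{weights lemma}
In cases \textup{(A)} and \textup{(B)} of Theorem \ref{fiber theorem}, let
$1<\tau\leq1+\beta^2$ and let $q$ be given by \eqref{q formula}.  Then
$q^n\rho_\tau^W$ is admissible, and
\begin{equation}\label{full mass}
 \sqrt\tau\int_{D_\tau}q^n\dd\rho_\tau^W=2^{-an}j(\tau).
\end{equation}
\end{lemma}

\begin{proof}
The substitution $t=h/(1+s^2)$ shows that the Abel transform of $t^{-k-1/2}$ is
\[
 h^{-k}\int_0^{\sqrt{h-1}}(1+s^2)^{k-1}\dd s .
\]
Write $h=\sec^2\alpha$ with $0\leq\alpha<\pi/2$.  For $k=0,1,2$ this transform
equals, respectively,
\begin{equation}\label{three transforms}
 \alpha,\qquad\sin\alpha\cos\alpha,\qquad
 \tfrac13\sin\alpha\cos\alpha+\tfrac23\sin\alpha\cos^3\alpha .
\end{equation}

\smallskip
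\noindent\textit{Case} (A).  For the two weights in \eqref{weights}, formula
\eqref{three transforms} gives, respectively,
\begin{align*}
 G&=\tfrac12(\alpha+\sin\alpha\cos\alpha)=\int_0^\alpha\cos^2s\dd s,\\
 G&=\tfrac18(3\alpha+3\sin\alpha\cos\alpha+2\sin\alpha\cos^3\alpha)
 =\int_0^\alpha\cos^4s\dd s .
\end{align*}
Both are increasing, so Lemma \ref{Abel lemma} gives admissibility.

The $\sigma_{\tau-t}$-average of $(2q)^n$ is $K_n(t/\tau)$, where $K_n(z)$ is the
average of $(1+\sqrt{1-z}\cos s)^n$ over $s\in[0,2\pi]$.  Explicitly,
\[
 K_2=\frac{3-z}2,\qquad K_3=\frac{5-3z}2,\qquad K_4=\frac{35-30z+3z^2}8 .
\]
Since $K_n(1)=1$, integration by parts yields
\begin{equation}\label{mass by parts}
 \int(2q)^n\dd\rho_\tau^W
 =W(\tau)-\frac1\tau\int_1^\tau K_n'(t/\tau)W(t)\dd t .
\end{equation}
For $n=2,3$ we have $\int_1^\tau W\dd t=\tau^{1/2}-\tau^{-1/2}$.  Multiplied by
$\sqrt\tau$, the right side of \eqref{mass by parts} becomes
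\[
 \frac12\Bigl(1+\frac1\tau\Bigr)+\frac{2n-3}2\Bigl(1-\frac1\tau\Bigr)
 =n-1-\frac{n-2}\tau .
\]
For $n=4$ we have
\begin{align*}
 \int_1^\tau W\dd t&=\tfrac14\bigl(3\tau^{1/2}-2\tau^{-1/2}-\tau^{-3/2}\bigr),\\
 \int_1^\tau tW\dd t&=\tfrac14\bigl(\tau^{3/2}+2\tau^{1/2}-3\tau^{-1/2}\bigr),
\end{align*}
and the same quantity is
\[
 \frac18\Bigl(3+\frac2\tau+\frac3{\tau^2}\Bigr)
 +\frac{15}{16}\Bigl(3-\frac2\tau-\frac1{\tau^2}\Bigr)
 -\frac3{16}\Bigl(1+\frac2\tau-\frac3{\tau^2}\Bigr)=3-\frac2\tau .
\]
This proves \eqref{full mass}.

\smallskip
\noindent\textit{Case} (B).  Here $q=1$, and \eqref{full mass} holds because the
total mass is $\tau^{-\gamma}$.  If $\gamma=\frac12$, then $G=\alpha$ is
increasing and Lemma \ref{Abel lemma} applies.

If $\gamma=\frac32$, then $G=\sqrt{h-1}/h$ is not monotone, and we compute the
mass $M(d)$ of the half-plane $\{z_1>d\}$ directly.  For $d^2<\tau-1$ put
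$h=\tau-d^2$ and $c=\sqrt{h-1}$.  By Lemma \ref{Abel lemma},
$M'(d)=(h-2)/(\pi ch^2)$.  Since $d^2+\tau c^2=(\tau-1)h$, there is an angle
$\psi\in(0,\pi)$ with
\[
 \cos\psi=\frac{d}{\sqrt{(\tau-1)h}},\qquad
 \sin\psi=\frac{\sqrt\tau\,c}{\sqrt{(\tau-1)h}} .
\]
Then $\psi'(d)=-\sqrt\tau/(ch)$ and
$(\tau-1)\sin\psi\cos\psi=\sqrt\tau\,cd/h$.  Therefore
\begin{align*}
 \frac{\mathrm d}{\mathrm dd}\bigl(\psi+(\tau-1)\sin\psi\cos\psi\bigr)
 &=\sqrt\tau\,\frac{h(c^2-d^2-1)+2c^2d^2}{ch^2}\\
 &=\tau^{3/2}\,\frac{h-2}{ch^2}.
\end{align*}
Both $M$ and $\psi$ tend to zero as $d\uparrow\sqrt{\tau-1}$, so
\[
 M(d)=\frac{2\psi+(\tau-1)\sin2\psi}{2\pi\tau^{3/2}} .
\]
We have $\tau-1\leq\beta^2\leq4$.  The numerator is clearly nonnegative if
$2\psi\leq\pi$ or $2\psi\geq4$.  In between, it is at least
$2\psi-4(2\psi-\pi)\geq4\pi-12>0$.  Lemma \ref{planar lemma} now gives
admissibility.
\end{proof}

\medskip
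\noindent\textit{Why dimension four appears.}
The function $j$ in case (A) is forced by the isoperimetric profile, as
\eqref{budget} below shows.  The Volterra equation \eqref{full mass} then
determines $W$.  For $n=5$ its solution is
$\frac18(2t^{-1/2}+t^{-3/2}+5t^{-7/2})$, whose Abel transform
$\int_0^\alpha\cos^4s\cos2s\dd s$ is not monotone.  The model $a=0$ is
insensitive to $n$, but it cannot reach the hemisphere.  Indeed, let $\Sigma$ be
an equator, let $u$ be constant, and let $j=1/\tau$.  Then
\eqref{fiber estimate} reads
$\kappa^n|\Sph^n|\geq\int_{S_\theta}\sec^2\phi\dd\mu$, which fails for $\theta$
near $\pi/2$.

\begin{proof}[Proof of Theorem \ref{fiber theorem} for hypersurfaces]
For $t\geq1$ set
\[
 J(t)=\int_{\Omega\cap\{\tau>t\}}\frac{\sqrt\tau}{\vartheta}
 \int f_x\dd\sigma_{\tau-t}\dd\mu,
\]
and let $J_*$ be the corresponding function for the model.  In polar
coordinates, \eqref{comparison identity} says that $J(t)=J_*(t)$ for almost
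every $t>1$.  By dominated convergence, $J_*(t)\to J_*(1)$ as $t\downarrow1$.
The functions $f_x$ are upper semicontinuous and uniformly bounded, so Fatou's
lemma gives $\limsup_{t\downarrow1}J(t)\leq J(1)$.  Hence $J(1)\geq J_*(1)$.

Add $\int_1^\infty W'J\dd t=\int_1^\infty W'J_*\dd t$ to this inequality.  By
\eqref{signed measure} and \eqref{full mass}, the result is
\[
 \int_\Omega\frac{\sqrt\tau}{\vartheta}\int_{D_\tau}f_x\dd\rho_\tau^W\dd\mu
 \geq2^{-an}\int_{S_\theta}j(\tau_*)\dd\mu .
\]
On the other hand, Lemmas \ref{layer lemma} and \ref{weights lemma} give
\begin{equation}\label{one fiber}
 \sqrt\tau\int_{D_\tau}f_x\dd\rho_\tau^W\leq2^{-an}b(x)j(\tau)
 \qquad\text{for every }x\in\Omega .
\end{equation}
This proves \eqref{fiber estimate}.  The model gives equality by Lemma
\ref{model lemma}.

If equality holds in \eqref{fiber estimate}, then it holds in \eqref{one fiber}
for almost every $x$.  Fix such a point with $b(x)>0$, and put
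$\nu=q^n\rho_\tau^W$.  By \eqref{layer cake}, for almost every $s\in(0,b(x))$,
\[
 \nu(B_s\cap\partial D_\tau)\geq\nu(B_s)=\nu(D_\tau)>0 .
\]
Letting $s\uparrow b(x)$, we find that $B_{b(x)}$ meets the circle
$\partial D_\tau$ in a set of positive length.  Since $B_{b(x)}$ is convex, it has
nonempty interior.  On this set $\det Q_x=b(x)q_x^n$.
\end{proof}

In codimension three the fibers are four-dimensional.  For a bounded convex set
$B\subset\R^4$, let $A_B(s)\in[0,1]$ be the fraction of the sphere
$\{|\zeta|^2=s\}$ that lies in $B$.  We use the following estimate of Han and Xu
\cite[Lemma~3.3]{HanXu}, which they derive from the spherical Steiner formula and
Gauss--Bonnet.  If $0\notin\inter B$, then $sA_B(s)$ has locally bounded
variation on $(0,\infty)$ and
\begin{equation}\label{Han Xu}
 \mathrm d\bigl(sA_B(s)\bigr)\leq\tfrac12\dd s
\end{equation}
as distributions.

\begin{lemma}\label{four lemma}
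Let $\tau>1$ and $\gamma>0$ satisfy $\gamma(\tau-1)\leq\frac12$, and let
$\psi\in C_c^\infty(1,\infty)$ be nonnegative.  Then the measure
$(\psi'-\gamma\psi)(\tau-|\zeta|^2)\dd\zeta$ on $D_\tau\subset\R^4$ is admissible.
\end{lemma}

\begin{proof}
Let $B\subset D_\tau$ be compact and convex, and put $E(s)=s(1-A_B(s))$.  If
$0\in B$, then $A_B$ is nonincreasing, so $\mathrm dE\geq(1-A_B)\dd s$.  If
$0\notin B$, then $\mathrm dE\geq\frac12\dd s$ by \eqref{Han Xu}.  In both cases
\[
 \mathrm dE\geq\frac{E(s)}{2s}\dd s\geq\gamma E(s)\dd s
 \qquad\text{on }(0,\tau-1).
\]
The mass of $D_\tau\setminus B$ equals
\[
 \pi^2\int_0^{\tau-1}(\psi'-\gamma\psi)(\tau-s)\,E(s)\dd s
 =\pi^2\int_{(0,\tau-1)}\psi(\tau-s)\,\bigl(\mathrm dE-\gamma E\dd s\bigr)\geq0 .
\]
There are no boundary terms, because $E(0+)=0$ and $\psi$ vanishes near $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fiber theorem} in codimension three]
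Here $q=1$, $W(t)=t^{-\gamma}$, and
$\gamma(\tau-1)\leq\frac32\beta^2\leq\frac12$.  Let $\psi_\varepsilon\geq0$ be
smooth, with integral one and compact support in $(1,1+\varepsilon)$.  Put
$\chi_\varepsilon=\psi_\varepsilon'-\gamma\psi_\varepsilon+W''$ and
\begin{align*}
 M_\varepsilon(\tau)&=\int_{D_\tau}\chi_\varepsilon(\tau-|\zeta|^2)\dd\zeta\\
 &=\pi^2\int_1^\tau\Bigl[\bigl(1-\gamma(\tau-t)\bigr)\psi_\varepsilon(t)
 +(\tau-t)W''(t)\Bigr]\dd t .
\end{align*}
These functions are uniformly bounded on $[1,1+\beta^2]$.  By Taylor's formula,
$\sqrt\tau M_\varepsilon(\tau)\to\pi^2\sqrt\tau\,W(\tau)=\pi^2j(\tau)$ for every
$\tau>1$.  Lemmas \ref{layer lemma} and \ref{four lemma} give
\[
 \int_{D_\tau}\chi_\varepsilon(\tau-|\zeta|^2)f_x\dd\zeta
 \leq b(x)M_\varepsilon(\tau)-\delta(x),
\]
where
\[
 \delta(x)=\int_{D_\tau}W''(\tau-|\zeta|^2)\bigl(b(x)-f_x\bigr)\dd\zeta\geq0 .
\]
Insert this in \eqref{comparison identity} and let $\varepsilon\downarrow0$.  We
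obtain
\[
 \int_\Omega\frac b\vartheta\,j(\tau)\dd\mu
 \geq\int_{S_\theta}j(\tau_*)\dd\mu
 +\frac1{\pi^2}\int_\Omega\frac{\sqrt\tau}{\vartheta}\,\delta\dd\mu,
\]
which contains \eqref{fiber estimate}.  Equality forces $\delta(x)=0$ for almost
every $x$.  Since $W''>0$, for these $x$ we have $f_x=b(x)$ almost everywhere on
$D_\tau$.  If $b(x)>0$, the compact set $B_{b(x)}$ is then all of $D_\tau$.
\end{proof}

\section{Applications}\label{section applications}

\subsection{The isoperimetric inequality}

Let $\Sigma$ and $r$ be as in Corollary \ref{main corollary}, and write
\[
 \cP=|\partial\Sigma|+\int_\Sigma|H|\dd\mu .
\]
In case (C) we regard $\Sph^{n+m}$ as a totally geodesic subsphere of
$\Sph^{n+3}$, so we may assume that $m=3$.  Put $a=1$ in case (A) and $a=0$ in
cases (B) and (C).  The parameter $\beta$ is found together with $u$, and the
radius $\theta$ in \eqref{model} need not equal $r$.

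\begin{lemma}\label{existence lemma}
Assume that $\Sigma$ is connected and $\cP>0$.  There are $\beta>0$ and
$u\in C^2(\Sigma)$ such that
\begin{equation}\label{Neumann problem}
 \Delta u=F-\beta|H|\quad\text{in }\Sigma,\qquad
 \partial_\eta u=\beta\quad\text{on }\partial\Sigma,
\end{equation}
where
\[
 F=\begin{cases}
 \dfrac n2-\dfrac{n-2}2\min\{|\nabla u|^2,\beta^2\}&\text{if }a=1,\\[6pt]
 n+|\nabla u|^2&\text{if }a=0.
 \end{cases}
\]
If $a=0$, one can take $\beta\leq\tan r$.  For $x\in\Omega$ and
$(\ell,y)\in\cC_x$,
\begin{equation}\label{determinant bound}
 0\leq(\det Q_x)^{1/n}\leq\frac{\tr Q_x}n\leq q_x .
\end{equation}
In particular, $b\leq1$.
\end{lemma}

\begin{proof}
For any $u$ satisfying \eqref{boundary condition}, the bound $|y|\leq\beta\ell$
gives
\begin{equation}\label{trace bound}
 \tr Q_x(\ell,y)\leq n(1-\ell)+\ell\bigl(\Delta u+\beta|H|-|v|^2\bigr)
 \qquad\text{on }\cC .
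\end{equation}
For a solution of \eqref{Neumann problem} we have
$F-|v|^2=n-\frac{an}2(1+|v|^2)$ on $\Omega$, so the right side equals $nq_x$.
The arithmetic--geometric mean inequality then gives
\eqref{determinant bound}.  It remains to construct the solution.

Suppose first that $a=1$.  For a continuous function $\omega:\Sigma\to[0,1]$, let
$\beta_\omega$ be the unique positive solution of
\[
 \frac{n|\Sigma|}{2\beta}-\frac{n-2}2\,\beta\int_\Sigma\omega\dd\mu=\cP .
\]
It depends continuously on $\int_\Sigma\omega\dd\mu\in[0,|\Sigma|]$, and so stays
in a compact subset of $(0,\infty)$.  This equation is the solvability condition
for
\[
 \Delta U=\frac n{2\beta_\omega}-\frac{n-2}2\beta_\omega\,\omega-|H|,\qquad
 \partial_\eta U=1,\qquad\int_\Sigma U\dd\mu=0 .
\]
By the $W^{2,p}$ estimates for the Neumann problem \cite{ADN}, the solution
$U_\omega$ is bounded in $C^{1,1/2}(\Sigma)$ independently of $\omega$, and it
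depends continuously on $\omega$ in that space.  Hence
$\omega\mapsto\min\{|\nabla U_\omega|^2,1\}$ is a continuous compact self-map of
the closed convex set $C(\Sigma;[0,1])$.  By Schauder's theorem it has a fixed
point $\omega$, which is H\"older continuous.  Since $|H|$ is Lipschitz,
$U_\omega\in C^2(\Sigma)$ by \cite[Section~6.7]{GilbargTrudinger}.  Take
$\beta=\beta_\omega$ and $u=\beta U_\omega$.

Now suppose that $a=0$.  For $\beta\geq0$ let
\[
 \lambda(\beta)=\min_{\|w\|_{L^2(\Sigma)}=1}
 \left\{\int_\Sigma\bigl(|\nabla w|^2+\beta|H|w^2\bigr)\dd\mu
 +\beta\int_{\partial\Sigma}w^2\right\}.
\]
This function is continuous, and $\lambda(0)=0$.  A nonnegative minimizer $w$
belongs to $C^2(\Sigma)$.  It is positive up to the boundary by the strong
maximum principle and Hopf's lemma.  Thus $u=-\log w$ satisfies
\[
 \Delta u=\lambda(\beta)+|\nabla u|^2-\beta|H|,\qquad\partial_\eta u=\beta .
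\]
We claim that $\lambda(\tan r)\geq n$.  If not, take $\beta=\tan r$, so that
$\theta=r$.  By \eqref{trace bound} and $\ell\geq1-\kappa$,
\[
 0\leq\tr Q_x\leq n-(1-\kappa)\bigl(n-\lambda(\beta)\bigr)\qquad\text{on }\cC .
\]
Hence $b\leq1-\varepsilon$ for some $\varepsilon\in(0,1)$.  Theorem
\ref{fiber theorem} with $j=1$ gives $V(r)\leq(1-\varepsilon)|\Sigma|$, a
contradiction.  The claim follows, and by continuity $\lambda(\beta)=n$ for some
$\beta\in(0,\tan r]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main corollary}]
Define the isoperimetric profile $I$ by $I(V(s))=P(s)$ and $I(0)=0$.  Since
$I'(V(s))=(n-1)\cot s$, it is strictly concave.

\medskip
\noindent\textbf{Step 1: The inequality for connected submanifolds.}
Assume that $\Sigma$ is connected and $\cP>0$.  Take $\beta$ and $u$ from Lemma
\ref{existence lemma}, let $\theta$ be as in \eqref{model}, and put
$k=(n-1)\cot\theta$.  Let $j(\tau)=n-1-(n-2)/\tau$ if $a=1$, and $j(\tau)=1/\tau$
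if $a=0$.  Theorem \ref{fiber theorem} applies in each of the three cases.

If $a=1$, then $\beta k=\frac{n-1}2(1-\beta^2)$.  If $a=0$, then $\beta k=n-1$.
In both cases, substitution gives
\begin{equation}\label{budget}
 F-\beta k=\frac{1+\beta^2}{1+a}\,j(\tau)\quad\text{on }\Omega,
 \qquad F-\beta k>0\quad\text{on }\Sigma .
\end{equation}
Integrating \eqref{Neumann problem} gives $\int_\Sigma F\dd\mu=\beta\cP$.  By the
proof of Lemma \ref{model lemma}, $u_*$ solves \eqref{Neumann problem} on
$S_\theta$, so the same identities hold for the model.  Using
$b\leq1\leq\vartheta$ and Theorem \ref{fiber theorem}, we obtain
\begin{equation}\label{chain}
\begin{split}
 \beta\bigl(\cP-k|\Sigma|\bigr)=\int_\Sigma(F-\beta k)\dd\mu
 &\geq\frac{1+\beta^2}{1+a}\int_\Omega\frac b\vartheta\,j(\tau)\dd\mu\\
 &\geq\frac{1+\beta^2}{1+a}\int_{S_\theta}j(\tau_*)\dd\mu\\
 &=\beta\bigl(P(\theta)-kV(\theta)\bigr).
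\end{split}
\end{equation}
Since $k=I'(V(\theta))$, concavity of $I$ yields
\[
 \cP\geq P(\theta)+k\bigl(V(r)-V(\theta)\bigr)\geq P(r).
\]

The case $\cP=0$ cannot occur.  Otherwise remove from $\Sigma$ an open geodesic
ball of radius $\varepsilon$ and apply the inequality just proved to the
remainder.  As $\varepsilon\downarrow0$, its left side tends to $0$ and its right
side tends to $P(r)>0$.

\medskip
\noindent\textbf{Step 2: Equality for connected submanifolds.}
Caps give equality.  Conversely, assume that $\cP=P(r)$.  Then $\theta=r$ by
strict concavity, and both inequalities in \eqref{chain} are equalities.  By
\eqref{budget}, $\Omega$ has full measure and $b=\vartheta=1$ almost everywhere.
In particular, $|\nabla u|\leq\beta$ on $\Sigma$.

By the last assertion of Theorem \ref{fiber theorem}, for almost every $x$ we
have $\det Q_x=q_x^n$ on a nonempty open set contained in $\cC_x$.  Equality in
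\eqref{determinant bound} gives $Q_x=q_xg$ there.  Both sides are affine in
$(\ell,y)$, and comparison of coefficients gives
\begin{equation}\label{rigidity}
 \II=0,\qquad D^2u-v\otimes v=\Bigl(1-\frac a2(1+|v|^2)\Bigr)g .
\end{equation}
By continuity these identities hold on all of $\Sigma$.  Hence $X$ is a local
isometry into a totally geodesic $\Sph^n$.

Put $w=e^{-u}$ and $\Lambda=a(w^2+|\nabla w|^2)/(2w)$.  Then \eqref{rigidity}
says that $D^2w=(\Lambda-w)g$.  Differentiation shows first that $\Lambda$ is
constant, and then that the vector
\[
 e=\nabla w+(w-\Lambda)X\in\R^{n+m+1}
\]
is constant.  We have $w=\Lambda+\langle e,X\rangle$ and $\Lambda=a|e|$.  Since
$w>0$, the vector $e$ is nonzero.  Thus $w=|e|(a+\cos\phi)$, where $\phi$ is the
distance from $X$ to $e/|e|\in\Sph^n$, and $|\nabla u|=\tan\frac\phi{1+a}$.

It follows that $X(\Sigma)$ lies in the cap $S_r$ centered at $e/|e|$.  On
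$\partial\Sigma$ we have $|\nabla u|\geq\partial_\eta u=\beta$, so
$X(\partial\Sigma)\subset\partial S_r$.  Since $X$ is open on $\inter\Sigma$, it
restricts to a proper local diffeomorphism $\inter\Sigma\to\inter S_r$.  This is
a covering of a simply connected manifold by a connected one, and hence a
diffeomorphism.  If two boundary points had the same image, disjoint
neighborhoods of them would have overlapping images in $\inter S_r$, which is
impossible.  Therefore $X$ is an embedding onto $S_r$.

\medskip
\noindent\textbf{Step 3: Disconnected submanifolds.}
Let $\Sigma_1,\dots,\Sigma_N$ be the components of $\Sigma$.  Each has volume at
most $V(r)$, so Step~1 applies to it.  Since $I$ is strictly concave and
$I(0)=0$,
\[
 \cP\geq\sum_{i=1}^NI(|\Sigma_i|)\geq I(|\Sigma|)=P(r),
\]
and the second inequality is strict if $N\geq2$.
\end{proof}

\subsection{Spherical symmetrization on minimal submanifolds}
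\label{section symmetrization}

For a nonnegative measurable function $f$ on $\Sigma$, let $f^*$ be the function
on $S_r$ that is equimeasurable with $f$ and nonincreasing in the distance to
the center.  Corollary \ref{main corollary} allows us to apply the classical
rearrangement argument; compare \cite{BerardMeyer}.

\begin{corollary}[Sharp P\'olya--Szeg\H{o} and Faber--Krahn inequalities]
Under the hypotheses of Corollary \ref{main corollary}, assume that $H=0$, and
let $1<p<\infty$.  For every nonnegative $f\in W_0^{1,p}(\Sigma)$ one has
$f^*\in W_0^{1,p}(S_r)$ and
\[
 \int_{S_r}|\nabla f^*|^p\dd\mu\leq\int_\Sigma|\nabla f|^p\dd\mu .
\]
Consequently, the first Dirichlet eigenvalue of the $p$-Laplacian on $\Sigma$ is
at least that of $S_r$.
\end{corollary}

\begin{proof}
Let $f\geq0$ be smooth, nonzero, and compactly supported in $\inter\Sigma$.  For
$0<s<\max f$ define $\varrho(s)\leq r$ by $V(\varrho(s))=|\{f>s\}|$.  If $s$ is a
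regular value, Corollary \ref{main corollary} applied to $\{f\geq s\}$ gives
$|\{f=s\}|\geq P(\varrho(s))$.  By the coarea formula, for almost every $s$,
\[
 P(\varrho)|\varrho'|\geq\int_{\{f=s\}}\frac1{|\nabla f|}
 \geq\frac{P(\varrho)}{\max|\nabla f|}.
\]
Hence the generalized inverse of $\varrho$ is Lipschitz, and so is $f^*$.
Moreover, $|\nabla f^*|=1/|\varrho'(s)|$ on $\{f^*=s\}$ for almost every $s$.
H\"older's inequality on the level set gives
\[
 \int_{\{f=s\}}|\nabla f|^{p-1}
 \geq\frac{P(\varrho)^p}{\bigl(P(\varrho)|\varrho'|\bigr)^{p-1}}
 =\int_{\{f^*=s\}}|\nabla f^*|^{p-1}.
\]
Integration in $s$ proves the inequality for smooth $f$.  The general case
follows by approximation, because rearrangement does not increase $L^p$
distances and the energy is weakly lower semicontinuous.  Since
$\|f^*\|_{L^p}=\|f\|_{L^p}$, the Rayleigh quotient gives the eigenvalue bound.
\end{proof}

\begin{thebibliography}{99}

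\bibitem{ADN}
S.~Agmon, A.~Douglis and L.~Nirenberg,
\emph{Estimates near the boundary for solutions of elliptic partial differential
equations satisfying general boundary conditions.~I},
Comm. Pure Appl. Math. \textbf{12} (1959), 623--727.

\bibitem{Allard}
W.~K. Allard, \emph{On the first variation of a varifold},
Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{Almgren}
F.~Almgren, \emph{Optimal isoperimetric inequalities},
Indiana Univ. Math. J. \textbf{35} (1986), 451--547.

\bibitem{BarbosaDoCarmo}
J.~L. Barbosa and M.~do Carmo,
\emph{A proof of a general isoperimetric inequality for surfaces},
Math. Z. \textbf{162} (1978), 245--261.

\bibitem{BerardMeyer}
P.~B\'erard and D.~Meyer,
\emph{In\'egalit\'es isop\'erim\'etriques et applications},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 513--541.

\bibitem{Brendle}
S.~Brendle,
\emph{The isoperimetric inequality for a minimal submanifold in Euclidean space},
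J. Amer. Math. Soc. \textbf{34} (2021), 595--603.

\bibitem{BrendleEichmair}
S.~Brendle and M.~Eichmair,
\emph{Proof of the Michael--Simon--Sobolev inequality using optimal transport},
J. Reine Angew. Math. \textbf{804} (2023), 1--10.

\bibitem{Cabre}
X.~Cabr\'e,
\emph{Elliptic PDE's in probability and geometry: symmetry and regularity of
solutions}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 425--457.

\bibitem{CaseMengesha}
J.~S. Case and D.~Mengesha,
\emph{The sharp $L^2$-Michael--Simon inequality}, arXiv:2610.12309.

\bibitem{Choe}
J.~Choe, \emph{Isoperimetric inequalities of minimal submanifolds},
in: Global Theory of Minimal Surfaces, Clay Math. Proc. \textbf{2},
Amer. Math. Soc., 2005, 325--369.

\bibitem{ChoeGulliver}
J.~Choe and R.~Gulliver,
\emph{Isoperimetric inequalities on minimal submanifolds of space forms},
Manuscripta Math. \textbf{77} (1992), 169--189.

\bibitem{Daners}
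D.~Daners,
\emph{A Faber--Krahn inequality for Robin problems in any space dimension},
Math. Ann. \textbf{335} (2006), 767--785.

\bibitem{Federer}
H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{GilbargTrudinger}
D.~Gilbarg and N.~S. Trudinger,
\emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GutierrezHuang}
C.~E. Guti\'errez and Q.~Huang,
\emph{The refractor problem in reshaping light beams},
Arch. Ration. Mech. Anal. \textbf{193} (2009), 423--443.

\bibitem{HanXu}
B.-X. Han and Z.-F. Xu,
\emph{Optimal transport and the ABP method in higher codimension},
arXiv:2608.27248.

\bibitem{HoffmanSpruck}
D.~Hoffman and J.~Spruck,
\emph{Sobolev and isoperimetric inequalities for Riemannian submanifolds},
Comm. Pure Appl. Math. \textbf{27} (1974), 715--727.

\bibitem{KloecknerKuperberg}
B.~R. Kloeckner and G.~Kuperberg,
\emph{The Cartan--Hadamard conjecture and the Little Prince},
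Rev. Mat. Iberoam. \textbf{35} (2019), 1195--1258.

\bibitem{MichaelSimon}
J.~H. Michael and L.~M. Simon,
\emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$},
Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem{Schmidt}
E.~Schmidt,
\emph{Die Brunn--Minkowskische Ungleichung und ihr Spiegelbild sowie die
isoperimetrische Eigenschaft der Kugel in der euklidischen und nichteuklidischen
Geometrie.~I}, Math. Nachr. \textbf{1} (1948), 81--157.

\end{thebibliography}

\end{document}
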